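\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{deft}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\K}{\mathsf K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Stability from an arbitrary boundary patch]{Logarithmic stability for a magnetic Schr\"odinger operator with data on an arbitrary boundary patch}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the inverse boundary value problem for a magnetic Schr\"odinger operator in dimension $n\ge2$, with Dirichlet and Neumann data confined to one arbitrarily small piece of the boundary. The boundary need not be flat or smooth, and the potentials are not assumed to be known near it. We prove estimates with a single logarithm for the magnetic field and the electric potential, on every subdomain that stays away from the inaccessible part of the boundary. The potentials are bounded, satisfy a Besov bound of small positive order, and may be complex and matrix valued.
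\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\Omega\subset\R^n$, $n\ge2$, be a bounded connected open set. This paper concerns the operator
\[
\mathcal L_{A,q}=(D+A)^2+q=-(\nabla+iA)^2+q,\qquad D=-i\nabla,
\]
acting on $\C^m$-valued functions. The components of the magnetic potential $A$ and the electric potential $q$ are bounded functions whose values are complex $m\times m$ matrices. For $m=1$ this is the usual magnetic Schr\"odinger operator. For $m>1$ it is the Schr\"odinger operator with an external Yang--Mills field.

Fix an open ball $B_\Gamma$ that meets both $\Omega$ and $\R^n\setminus\overline\Omega$. The accessible part of the boundary is $\Gamma=\partial\Omega\cap B_\Gamma$, and the inaccessible part is $\Gamma_0=\partial\Omega\setminus\Gamma$. The local Cauchy data set $C^\Gamma_{A,q}$ records, on $\Gamma$, the Dirichlet and Neumann values of the solutions of $\mathcal L_{A,q}u=0$ that vanish on $\Gamma_0$. It does not see the gauge transformations
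\[
A^g=gAg^{-1}+i(\nabla g)g^{-1},\qquad q^g=gqg^{-1}
\]
with $g=I$ on $\Gamma$. The stability problem asks how well $C^\Gamma_{A,q}$ determines $(A,q)$ modulo gauge.

Potenciano-Machado \cite{PM} obtained logarithmic estimates for $m=1$ and $n\ge3$, when $\Gamma_0$ lies in a hyperplane and all the rest of the boundary is accessible. We remove this geometric hypothesis. We write $C_j^\Gamma=C^\Gamma_{A_j,q_j}$. The distance between Cauchy data sets and the admissible class $\mathscr A(\Omega,M,s)$ are defined in Section~\ref{sec:prel}. The a priori bounds are those of \cite{CP,PM}.

\begin{thm}[Stability up to gauge]\label{main}
Let $M>0$ and $s\in(0,1/2)$, and let $\Omega'\subset\Omega$ be open with $\overline{\Omega'}\subset\Omega\cup\Gamma$. There are $C,\sigma>0$, depending only on $n,m,\Omega,B_\Gamma,\Omega',M,s$, with the following property. If $(A_1,q_1),(A_2,q_2)\in\mathscr A(\Omega,M,s)$ and
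\[
\dist(C_1^\Gamma,C_2^\Gamma)\le\eps,\qquad 0<\eps\le e^{-C},
\]
then there is a continuous invertible matrix function $g\in H^1(\Omega')$ with $|g|+|g^{-1}|\le C$ such that
\[
\|A_2-A_1^g\|_{L^2(\Omega')}+\|q_2-q_1^g\|_{L^2(\Omega')}\le C|\log\eps|^{-\sigma}.
\]
\end{thm}

\begin{thm}[Stability for the magnetic field and the electric potential]\label{scalar}
If moreover $m=1$, then
\[
\|d(A_1-A_2)\|_{H^{-1}(\Omega')}+\|q_1-q_2\|_{L^2(\Omega')}\le C|\log\eps|^{-\sigma}.
\]
\end{thm}

A power of the logarithm is the best possible modulus. Mandache \cite{Ma} showed this for $A=0$, full data, and potentials supported in a fixed compact subset of $\Omega$. Our exponent $\sigma$ is not explicit and depends on $\Omega'$. We do not prove an estimate up to $\Gamma_0$, whereas the estimates of \cite{PM} hold up to the flat part of the boundary.

The proof studies a linear operator $T$, built from the data, which sends solutions of the first equation to solutions of the second. If the potentials were gauge equivalent, $T$ would be multiplication by $g$. Put $\tau=|\log\eps|$. We first show that, up to an exponentially small error, $Tu(y)$ depends only on the values of $u$ in a ball of radius $\tau^{-\gamma}$ around $y$. This comes from a maximum principle in position and frequency, carried out in conformal frames adapted to each point. The resulting bound for $T$ grows faster than any power of $\tau$. We then show that the moments of $T$ satisfy transport equations, and these reduce the bound to $\tau^{o(1)}$. It follows that $T$ is close to multiplication by its moment of order zero, which is the gauge.

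With full data, uniqueness for the magnetic problem is due to Sun \cite{Sun} for small fields, to Nakamura, Sun and Uhlmann \cite{NSU} for smooth potentials, and to Krupchyk and Uhlmann \cite{KU} for bounded ones. Eskin \cite{Es} treated Yang--Mills potentials. Logarithmic estimates were proved by Tzou \cite{Tz} and by Caro and Pohjola \cite{CP}. On surfaces, Andersson and Tzou \cite{AT} obtained a double logarithm.

With partial data, uniqueness was proved in \cite{DKSU1,Ch}, for boundary sets tied to the front and back faces of $\Omega$. The estimates for such sets involve two or three logarithms \cite{Tz,CDR,PM2,PRT}. Results in which the Neumann data are taken on an arbitrary open set assume that the potentials are known near the boundary \cite{BJ,ZY}.

With local data, the reflection argument of Isakov \cite{Is} led to the results of \cite{HW,KLU,PM}. For an arbitrary patch, uniqueness was known in the plane for smooth coefficients \cite{IUY}, and for the linearized problem \cite{DKSU2}. Uhlmann and Wang \cite{UW} proved a local result in dimension three. The work closest to ours is that of OpenAI \cite{O1,O2}. It proves uniqueness from an arbitrary patch in dimension $n\ge3$, for smooth metrics and for smooth unitary connections of rank two; see also \cite{CJLT}. These are uniqueness theorems for smooth coefficients. We know of no published stability estimate, with any modulus, for data on an arbitrary patch and a magnetic potential that is unknown near the boundary.

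The plan of transferring solutions across shrinking spheres, bounding the transfer and reading off its moments comes from \cite{O1,O2}. There it is carried out by continuing a mixed Green kernel. We use no such kernel and no result of those papers. The telescoping sum in Lemma~\ref{cross} is the classical argument for separately analytic functions. Runge approximation by duality is used as in \cite{RS}, Carleman estimates in negative Sobolev norms go back to \cite{ST}, and Lemma~\ref{glue} imitates the weighted integral formulas of \cite{BA}.

The letters $C,c,\gamma$ denote positive constants that may change from line to line. They depend on the a priori data and on the fixed sets in each statement, but not on the potentials or on $\eps$. Constants written $C_n,c_n$ depend only on $n$.

Section~\ref{sec:prel} contains the definitions and the basic estimates. In Section~\ref{sec:loc} we construct $T$ and prove that it is almost local. In Section~\ref{sec:bound} we bound it. Section~\ref{sec:end} completes the proofs of Theorems~\ref{main} and~\ref{scalar}.

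\section{Preliminaries -- Definitions and basic estimates}\label{sec:prel}

\subsection{Cauchy data and admissible potentials}
Put $\Omega_e=\Omega\cup B_\Gamma$, and extend all potentials by zero outside $\Omega$. Pairings between functions and distributions are bilinear. Let $H^1(\Omega,\Gamma)$ be the closure in $H^1(\Omega)$ of the restrictions of functions in $C_c^\infty(\Omega_e;\C^m)$, and let $[u]$ denote the class of $u$ modulo $H^1_0(\Omega)$. For a solution $u\in H^1(\Omega,\Gamma)$ of $\mathcal L_{A,q}u=0$, define
\[
\langle \mathsf N_{A,q}u,[v]\rangle=\int_\Omega(\nabla+iA)u\cdot(\nabla-iA^t)v+qu\cdot v,\qquad v\in H^1(\Omega,\Gamma).
\]
The set $C^\Gamma_{A,q}$ consists of the pairs $([u],\mathsf N_{A,q}u)$. With the quotient norm and its dual, put
\[
\dist(C_1^\Gamma,C_2^\Gamma)=\max_{j\ne k}\ \sup_{\|u_j\|_{H^1(\Omega)}=1}\ \inf_{u_k}
\Big(\|[u_j-u_k]\|+\|\mathsf N_{A_j,q_j}u_j-\mathsf N_{A_k,q_k}u_k\|\Big),
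\]
where $u_j,u_k$ range over solutions of the respective equations. In \cite{CP,PM} one normalizes the smaller quantity $\|[u_j]\|$ instead, so our hypothesis is weaker. If zero is not a Dirichlet eigenvalue, this distance is at most the norm of the difference of the local Dirichlet--Neumann maps.

We write $(A,q)\in\mathscr A(\Omega,M,s)$ if both $F=A$ and $F=q$ satisfy
\[
\|F\|_{L^\infty(\R^n)}\le M,\qquad \|F(\cdot+h)-F\|_{L^2(\R^n)}\le M|h|^s\quad(h\in\R^n).
\]
The second bound is used only in Section~\ref{sec:end}.

\subsection{Solutions and a Carleman estimate}
In this section $L=\mathcal L_{A,q}$ with $|A|,|q|\le M$. Its transpose has the same form. Solutions belong to $W^{1,p}_{\rm loc}$ for all $p<\infty$, with the usual scale invariant interior estimates on balls of radius at most one. On small balls the Dirichlet problem is uniquely solvable, with $W^{1,p}$ estimates. We use these facts freely, together with
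\[
\|[L,\chi]v\|_{H^{-1}}\le C\|\chi\|_{C^2}\|v\|_{L^2(\supp\nabla\chi)}.
\]

If $\Theta$ is a M\"obius map and $Lu=0$, then $(|\Theta'|^{1-n/2}u)\circ\Theta^{-1}$ solves an equation of the same form. The potential $A$ transforms as a one-form, and $q$ is multiplied by $|\Theta'|^{-2}$. We call this a change of \emph{frame}. We use it on sets where $\Theta$ is bi-Lipschitz, and keep the notation for the transformed objects.

\begin{lem}\label{carl}
Let $\psi(x)=\eta\cdot x+\frac\alpha2|x|^2+\frac\beta2\big(|x|^2-2(e\cdot x)^2\big)$, where $|e|=1$ and $\beta\ge0$. There are $C_n$ and $C=C(n,m,M)$ such that, if
\[
\alpha\ge\max(C,R^{-2}),\qquad |\eta|\ge C_n(\alpha+\beta)^2R/\alpha,
\]
then $\|e^\psi v\|_{H^1}\le C|\eta|\,\|e^\psi Lv\|_{H^{-1}}$ for all $v\in H^1$ supported in $B(0,R)$.
\end{lem}

\begin{proof}
Put $\mu=|\eta|$ and $\|v\|_t=\|(\mu^2-\Delta)^{t/2}v\|_{L^2}$. Note that $\mu R\ge1$ and $\mu\ge\sqrt\alpha$. Let $P=-(\nabla-\nabla\psi)^2$ and $P_0=-(\nabla-\eta)^2$. For $v\in H^2$ supported in $B(0,2R)$, commuting the symmetric and antisymmetric parts of $P$ gives
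\[
\|Pv\|_0^2\ge4\int\psi''(\nabla v,\nabla\bar v)+\psi''(\nabla\psi,\nabla\psi)|v|^2 .
\]
Replacing $\nabla\psi$ by $\eta$ costs $O((\alpha+\beta)^2R\mu^{-1}\|v\|_1^2)$. Every $\zeta\in\C^n$ satisfies $|\zeta|^2-2|e\cdot\zeta|^2\ge-|\zeta\cdot\zeta|$. Taking $\zeta=\xi+i\eta$ and using Plancherel's theorem, we find that the modified right side is at least $4\alpha\|v\|_1^2-4\beta\|P_0v\|_0\|v\|_0$. Also $\|(P-P_0)v\|_0=O((\alpha+\beta)R\|v\|_1)$. If $C_n$ is large the errors are absorbed, and
\begin{equation}\label{L2carl}
\sqrt\alpha\,\|v\|_1\le C\|Pv\|_0 .
\end{equation}

Now let $v\in H^1$ be supported in $B(0,R)$. The operator $P+4\mu^2$ is coercive on $H^1_0(B(0,2R))$. Hence there is $w$ in this space with $(P+4\mu^2)w=Pv$ and $\|w\|_1\le C\|Pv\|_{-1}$. Take $\chi\in C_c^\infty(B(0,2R))$ equal to one near $\overline{B(0,R)}$. Then
\[
P(v-\chi w)=4\mu^2\chi w-[P,\chi]w
\]
has $L^2$ norm at most $C\mu\|Pv\|_{-1}$. So \eqref{L2carl} gives $\sqrt\alpha\|v\|_1\le C\mu\|Pv\|_{-1}$. Finally $\|e^\psi(L+\Delta)e^{-\psi}v\|_{-1}\le C\mu^{-1}\|v\|_1$, which is absorbed when $\alpha$ is large.
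\end{proof}

Take $\beta=0$ and fix $\alpha$. On a fixed ball, bounded changes of the weight only change the constant. So for every $\eta\in\R^n$ and $v$ supported in that ball,
\begin{equation}\label{lin}
\|e^{\eta\cdot x}v\|_{H^1}\le C(1+|\eta|)\|e^{\eta\cdot x}Lv\|_{H^{-1}} .
\end{equation}
Applying this to $L^t$, we obtain by duality linear operators $G_\eta$ such that $LG_\eta f=f$ in the ball and
\begin{equation}\label{green}
\|e^{-\eta\cdot x}G_\eta f\|_{H^1}\le C(1+|\eta|)\|e^{-\eta\cdot x}f\|_{H^{-1}} .
\end{equation}

\subsection{Propagation of smallness and Runge approximation}

\begin{lem}\label{small}
The following inequalities hold for all $k\ge1$.

{\rm(a)} Let $B$ be a ball, $x_*\in\partial B$ and $h,\delta>0$. There are $h'>0$ and a compact set $Z\subset B\cap B(x_*,h)$ such that
\[
\|v\|_{H^1(B(x_*,h'))}\le Ce^{\delta k}\big(\|v\|_{L^2(Z)}+\|Lv\|_{H^{-1}(B(x_*,h))}\big)+Ce^{-k}\|v\|_{L^2(B(x_*,h))}.
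\]

{\rm(b)} Let $Y$ be open and connected, $U\subset Y$ a ball and $Z\Subset Y$ open. There is $\K\ge1$, depending only on these sets, such that
\[
\|v\|_{H^1(Z)}\le Ce^{\K k}\big(\|v\|_{L^2(U)}+\|Lv\|_{H^{-1}(Y)}\big)+Ce^{-k}\|v\|_{L^2(Y)}.
\]
\end{lem}

\begin{proof}
In a suitable frame $x_*=e_n$ and $B=\{|x|>1\}$. Fix a small $H$ and take $h'\ll\delta H$. Let $\chi$ be supported in $\{x_n>1-2H,\ |x|<1+3h'\}$ and equal to one on $\{x_n\ge1-H,\ |x|\le1+2h'\}$. Its gradient is supported in the union of $\{x_n\le1-H\}$ and a compact subset of $B$. Applying \eqref{lin} to $\chi v$ with $\eta=2ke_n/H$ gives (a).

By (a) and scaling, the norm on a ball $B(x,R)$ controls the norm on $B(x,(1+c)R)$ in the same sense, with the last norm taken over $B(x,2R)$. Composing these inequalities along chains of balls gives (b).
\end{proof}

If the chains have at most $J$ balls, then $\K$ and $\log C$ in (b) are at most $C^J$. For solutions, optimizing in $k$ turns (b) into a H\"older interpolation inequality whose exponent depends only on the sets.

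\begin{lem}\label{runge}
Let $\cO$ be a bounded connected open set, $U\Subset\cO$ a ball, and $\cS=\{u\in H^1_0(\cO):Lu=0\text{ in }\cO\setminus\overline U\}$.

{\rm(a)} For $w\in H^1_0(\cO)$ we have $\|w\|_{H^1}\le C(\|Lw\|_{H^{-1}(\cO)}+\|w\|_{L^2(U)})$. There is a bounded linear operator $\mathcal R:H^{-1}(\cO)\to H^1_0(\cO)$ with $L\mathcal Rf-f\in L^2(U)$.

{\rm(b)} Let $Y\subset\cO$ be open and connected, with $U\subset Y$. Suppose that $u\in H^1_0(\cO)$ and that $Lu$ is supported in a fixed compact subset of $Y$. For every $k\ge1$ there is $\tilde u\in\cS$ with
\[
\|\tilde u-u\|_{L^2(\cO\setminus Y)}\le Ce^{-k}\|u\|_{H^1},\qquad\|\tilde u\|_{H^1}\le Ce^{\K k}\|u\|_{H^1}.
\]
\end{lem}

\begin{proof}
The energy inequality bounds $\|w\|_{H^1}$ by $C(\|Lw\|_{H^{-1}}+\|w\|_{L^2})$. By Sobolev's inequality, $\|w\|_{L^2(\cO\setminus Z)}\le C|\cO\setminus Z|^c\|w\|_{H^1}$. Choose $Z\Subset\cO$ large and apply Lemma~\ref{small}(b) with $k$ large. This proves the estimate in (a). The same estimate for $L^t$ gives $\mathcal R$ by duality.

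For (b), apply Lemma~\ref{small}(b) to $L^t$ and use the Hahn--Banach theorem. This writes $Lu=f-Lw+f'$, where $f\in L^2(U)$, $w\in H^1_0(Y)$ and $f'\in L^2(Y)$ satisfy
\[
\|w\|_{H^1}\le Ce^{\K k}\|u\|_{H^1},\qquad \|f'\|_{L^2}\le Ce^{-k}\|u\|_{H^1}.
\]
Take $\tilde u=u+w-\mathcal Rf'$.
\end{proof}

By cutting off, (b) applies to any solution defined near a compact set $X\subset\cO\setminus\overline U$ with connected complement. It then gives an approximation on $X$. We need this also for small balls, where the chains have length $O(\log(1/\ell))$. Let $y$ lie in a fixed compact subset of $\cO\setminus\overline U$, and let $u$ be a solution in $B(y,\ell)$ with $|u|\le1$. For $k\ge1$ there is then $\tilde u\in\cS$ with
\begin{equation}\label{smallrunge}
\sup_{B(y,\ell/2)}|\tilde u-u|\le e^{-k},\qquad\|\tilde u\|_{H^1}\le\exp(k\ell^{-C}).
\end{equation}

\section{Locality of the transfer operator}\label{sec:loc}

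\subsection{From the boundary to the interior}
From now on the hypotheses of Theorem~\ref{main} are in force, $L_j=\mathcal L_{A_j,q_j}$ and $\tau=|\log\eps|$. Fix a ball $U$ with $3U\subset B_\Gamma\setminus\overline\Omega$, and put $\Omega_0=\Omega_e\setminus\overline U$. Let $\cS_j$ and $\mathcal R_j$ be given by Lemma~\ref{runge} for $L_j$ on $\Omega_e$. We write $\|u\|=\|u\|_{H^1(\Omega_e)}$.

\begin{lem}\label{transfer}
There is a linear operator $T:\cS_1\to\cS_2$ with $\|Tu\|\le C\|u\|$ and $\|Tu-u\|_{L^2(\Omega_e\setminus\Omega)}\le C\eps\|u\|$.
\end{lem}

\begin{proof}
Let $u\in\cS_1$. By hypothesis there is an $L_2$-solution $u_2\in H^1(\Omega,\Gamma)$ whose Cauchy data are within $2\eps\|u\|$ of those of $u|_\Omega$. Thus $u|_\Omega-u_2=w+e$, with $w\in H^1_0(\Omega)$ and $\|e\|_{H^1(\Omega)}\le3\eps\|u\|$. Extend $w$ by zero. The two operators agree outside $\Omega$, so
\[
f=L_2(u-w)-L_1u\quad\text{satisfies}\quad\|f\|_{H^{-1}(\Omega_e)}\le C\eps\|u\|.
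\]
By Lemma~\ref{runge}(a), $L_2$ is bounded below from $H^1_0(\Omega)$ to $H^{-1}(\Omega_e)$. Hence the $w\in H^1_0(\Omega)$ that minimizes the norm of $f$ is unique, and depends linearly and boundedly on $u$. With this choice, put $Tu=u-w-\mathcal R_2f$.
\end{proof}

\begin{deft}
A set $X\subset\Omega_e$ is a \emph{$(P,\lambda)$-carrier} for $y\in\Omega_0$ if
\[
|Tu(y)|\le P\|u\|_{L^2(X)}+e^{-\lambda}\|u\|\qquad\text{for all }u\in\cS_1 .
\]
\end{deft}

In that case the Hahn--Banach theorem gives a linear map $t_y:L^2(X)\to\C^m$ of norm at most $CP$ with $|Tu(y)-t_y(u)|\le Ce^{-\lambda}\|u\|$. We call $t_y$ a \emph{representative}. The goal of this section is the following result.

\begin{prop}\label{local}
For every compact $K\subset\Omega_0$ there are $C,\gamma$ such that, for $y\in K$ and $C\le\lambda\le\tau^\gamma$, the ball $B(y,1/\lambda)$ is an $(\exp((\log\lambda)^C),\lambda)$-carrier for $y$.
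\end{prop}

Call a point of $\Omega_0$ good if the proposition holds for some compact neighbourhood of it. In $3U\setminus\overline U$ the function $Tu-u$ is harmonic and of size $C\eps\|u\|$, so these points are good. Let $W$ be the component of the set of good points that contains them.

Suppose that $W\ne\Omega_0$. Then there are a point $x_*\in\partial W\cap\Omega_0$ and a ball $B$ with $x_*\in\partial B$ and $\overline B\setminus\{x_*\}\subset W$. We shall prove that $x_*$ is good, which is a contradiction.

For the rest of this section $C\le\lambda\le\tau^\gamma$, and $P$ stands for any quantity bounded by $\exp((\log\lambda)^C)$. We say that $X$ \emph{carries} $y$ if it is a $(P,\lambda/C)$-carrier for $y$.

A \emph{frame at $x_*$} is a M\"obius map $\Theta$ that takes the exterior of $B$ onto the unit ball, $x_*$ to $e_n$, and the opposite point of $\partial B$ to $-e_n$. By composing with hyperbolic translations of the unit ball, we can arrange that $\Theta$ maps the complement of a given neighbourhood of $x_*$ into a given neighbourhood of $-e_n$. In such a frame we put
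\[
\phi(y)=\tfrac12|y|^2+y_n,\qquad\cC(a)=\{|y|\le\tfrac65,\ \phi(y)\ge a\},\qquad a\ge\tfrac12 .
\]
These caps lie in $\{y_n\ge-1/4\}$. The part of $\cC(1/2)$ where $|y|\ge11/10$ is called the \emph{top layer}. It is a compact subset of $W$.

\subsection{Solutions of exponential growth}
For $\kappa\ge1$ and $0<\varrho\le1$ put
\[
\Phi_\varrho(z)=\kappa(|z|/\varrho-1)_+^2,\qquad\cM(t)=t+t^2/4\kappa .
\]
The Legendre transform of $\Phi_\varrho$ is $\cM(\varrho|\eta|)$. The next lemma shows that a functional is controlled by its action on solutions with linear weights.

\begin{lem}\label{glue}
Let $8(r+\varrho)\le\ell\le120$, $1\le\mu_0\le\kappa/\varrho$ and $\mu_1=20\kappa(r+\varrho)/\varrho^2$. Let $t$ be a linear map on $L^2(B(0,r))$ of norm at most $P$. Suppose that
\[
|t(v)|\le Qe^{\cM(\varrho|\eta|)}
\]
whenever $\mu_0\le|\eta|\le\mu_1$ and $v$ solves $Lv=0$ in $B(0,\ell)$ with $|v|\le e^{\eta\cdot x}$. Then every solution $u$ in $B(0,8(r+\varrho))$ with $|u|\le e^{\Phi_\varrho}$ satisfies
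\[
|t(u)|\le C\mu_1^{C_n}\big(Qe^{C_n\mu_0\varrho}+P\big).
\]
\end{lem}

\begin{proof}
Write $\Phi=\Phi_\varrho$ and $R=4(r+\varrho)$. Choose a standard partition of unity $\chi_j$ with supports of diameter $\mu_1^{-2}/2$, such that $\chi=\sum\chi_j$ equals one on $B(0,R)$ and each support meets this ball. Pick $x_j\in\supp\chi_j$. Let $\eta_j=\nabla\Phi(x_j)$ if this vector has length at least $\mu_0$. Otherwise let $\eta_j$ be any vector of length $\mu_0$. Then
\begin{equation}\label{young}
\cM(\varrho|\eta|)+\Phi(x_j)-\eta\cdot x_j\le C_n\mu_0\varrho
\end{equation}
for $\eta=\eta_j$. Indeed, the left side vanishes when $\eta=\nabla\Phi(x_j)$. If instead $|\nabla\Phi(x_j)|<\mu_0+1$, then $|x_j|\le2\varrho$, and \eqref{young} holds throughout the annulus $\mu_0\le|\eta|\le\mu_0+2$.

Use the operators \eqref{green} on $B(0,121)$, and write $G_j=G_{\eta_j}$. Put
\begin{gather*}
f_j=[L,\chi_j]u,\qquad f_{ij}=\chi_if_j-\chi_jf_i=-f_{ji},\\
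f_j'=(1-\chi)f_j+\chi_j[L,\chi]u.
\end{gather*}
Then $f_j=\sum_if_{ij}+f_j'$, and therefore
\begin{equation}\label{decomp}
\chi u=\sum_j(\chi_ju-G_jf_j)+\frac12\sum_{i,j}(G_j-G_i)f_{ij}+\sum_jG_jf_j' .
\end{equation}
The sources $f_j,f_{ij},f_j'$ are supported in $\supp\chi_j$ and have $H^{-1}$ norm at most $C\mu_1^{C_n}e^{\Phi(x_j)}$. The number of terms is at most $C\mu_1^{C_n}$.

Each term of the first sum is a solution. By \eqref{green} and interior estimates at scale $1/\mu_1$, it is bounded on $B(0,\ell)$ by $C\mu_1^{C_n}e^{\Phi(x_j)+\eta_j\cdot(x-x_j)}$. The hypothesis and \eqref{young} give the required bound for it.

In the second sum only overlapping supports occur, and for these $|\nabla\Phi(x_i)-\nabla\Phi(x_j)|\le1$. If $|\nabla\Phi(x_j)|\ge\mu_0+1$, then $|\eta_i-\eta_j|\le1$. The two weights are then comparable, and the same argument applies. Otherwise we join $\eta_i$ to $\eta_j$ by at most $C\mu_1$ steps of length at most one in the annulus above. We split $G_j-G_i$ accordingly and apply the argument to each step.

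Finally, $f_j'$ vanishes unless $|x_j|\ge3(r+\varrho)$. In that case $\eta_j=\nabla\Phi(x_j)$ and $\cM(\varrho|\eta_j|)\ge r|\eta_j|$. Hence
\[
|t(G_jf_j')|\le CP\mu_1^{C_n}e^{r|\eta_j|-\cM(\varrho|\eta_j|)}\le CP\mu_1^{C_n}.
\]
Since $t(\chi u)=t(u)$, the lemma follows from \eqref{decomp}.
\end{proof}

\subsection{Carriers of small fixed radius}

\begin{lem}\label{cross}
For every $r>0$ there is a frame at $x_*$ in which $B(y,r)$ carries $y$, for all $y\in\cC(1/2)$.
\end{lem}

\begin{proof}
Fix a connected open set $W_1$ that contains $\overline U$ and the centre of $B$, with $\overline{W_1}\subset W\cup\overline U$. Choose $h$ much smaller than the radius of $B$, with $B(x_*,4h)\subset\Omega_0\setminus\overline{W_1}$.

\emph{Step 1. There is $h'>0$ such that $B(x_*,h)$ carries all points of $B(x_*,h')$.}
Let $\K$ be the exponent for Runge approximation on $\overline{B(x_*,h/2)}$ of solutions defined in $B(x_*,h)$. Put $k_0=\lfloor\lambda/(\K+1)\rfloor$. By homogeneity, it suffices to show that $|Tu|\le P$ on $B(x_*,h')$ when $u\in\cS_1$, $\|u\|_{L^2(B(x_*,h))}\le1$ and $\|u\|\le e^{k_0}$.

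Let $u_k$, $1\le k\le k_0$, be the approximants from Lemma~\ref{runge}(b). Write $u=\sum_{k=0}^{k_0}v_k$, where $v_0=u_1$, $v_k=u_{k+1}-u_k$ for $0<k<k_0$, and $v_{k_0}=u-u_{k_0}$. Then
\[
\|v_k\|_{L^2(B(x_*,h/2))}\le Ce^{-k},\qquad\|v_k\|\le Ce^{\K k}.
\]
Apply Lemma~\ref{small}(a) to $Tv_k$ on $B(x_*,h/4)$, with $\delta=1/(2\K+2)$ and with $(\K+1)(k+1)$ in place of $k$. The set $Z$ is compact in $W$, so $|Tv_k|\le Pe^{-k}$ on $Z$. We obtain $|Tv_k|\le Pe^{-k/2}$ on a ball $B(x_*,h')$, and we sum over $k$.

\emph{Step 2. Removing a channel from the carrier.}
Let $J$ be a large integer, to be chosen in terms of $r$ and $n$. Choose the frame $\Theta$ so that the complement of $B(x_*,h')$ is mapped into $B(-e_n,2^{-3J-3})$. In this frame let
\[
\mathcal D=\{|x|\le2,\ |x+e_n|\ge2^{-3J-2},\ x_n+1\ge-\tfrac12|x+e_n|\}.
\]
The set $\{|x|>10\}\cup\{\infty\}$ is the image of a small ball in $B$ near $x_*$. The segment that joins this ball to the centre of $B$ is mapped into the ray $\{-te_n:t>1\}$, which misses $\mathcal D$. Let $Y$ be the union of $W_1$, the small ball and a thin tube around the segment. We take the tube so thin that $\overline Y\subset W\cup\overline U$ and $\overline Y$ misses $\mathcal D$.

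Let $\chi$ vanish near $\overline Y$ and equal one outside a slightly larger neighbourhood of it. The gradient of $\chi$ is supported in a compact subset of $W\setminus\overline Y$. Applying Lemma~\ref{runge}(a) to $\chi Tu$, we see that $\Omega_e\setminus\overline Y$ carries all points of $\mathcal D$.

Let $Y'\Subset Y$ be a thinner set of the same kind, with $11$ in place of $10$. Put $X=B(x_*,2h)\setminus\overline{Y'}$. We claim that $X$ carries all points of $\mathcal D$. Take $\chi_1\in C_c^\infty(B(x_*,2h))$ equal to one near $\overline{B(x_*,h)}$. Take $\chi_2$ equal to zero near $\overline{Y'}$ and to one near the complement of $Y$. For $u\in\cS_1$ put
\[
w=\chi_1u-\mathcal R_1\big(\chi_2[L_1,\chi_1]u\big).
\]
Both $\|w\|_{L^2(\Omega_e\setminus Y)}$ and $\|u-w\|_{L^2(B(x_*,h))}$ are at most $C\|u\|_{L^2(X)}$. Moreover $L_1w$ is supported in a compact subset of the connected set $Y\setminus\overline{B(x_*,h)}$. Approximate $w$ outside this set by $\tilde w\in\cS_1$, with $k=c\lambda$. Now estimate $T\tilde w$ using the carrier $\Omega_e\setminus\overline Y$, and $T(u-\tilde w)$ using the carrier $B(x_*,h)$. For small $c$ this proves the claim.

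Let $t_y$ be representatives on $X$. From now on we work in the frame, where $X\subset B(0,11)$. Let $\hat L_1$ have the potentials of $L_1$ near $\overline X$, and zero potentials elsewhere. The complement of $\overline X$ is connected, both in $\Omega_e$ and, in the frame, in $B(0,200)$. So solutions near $\overline X$ can be approximated on $X$ by elements of $\cS_1$, and also by $\hat L_1$-solutions in $B(0,150)$.

\emph{Step 3. Linear weights.}
Let $|\eta|\le c\lambda$, and let $\hat L_1u=0$ in $B(0,12)$ with $|u|\le e^{\eta\cdot x}$. Approximate $u$ on $X$ by $\tilde u\in\cS_1$, with error $e^{-20|\eta|}$, and put $v=T\tilde u$. If $c$ is small, then on $\mathcal D$
\[
|v(y)-t_y(u)|\le Pe^{-19|\eta|},\qquad|v(y)|\le Pe^{11|\eta|}.
\]
The points of $\mathcal D$ with $y_n\le-1$ or $|y|\ge3/2$ form a compact subset of $W$. On this set $|v(y)|\le Pe^{\eta\cdot y}$.

For $J\le j\le3J$ consider the half shells
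\[
\Sigma_j=\{2^{-j-1}\le|x+e_n|\le2^{-j},\ x_n\ge-1\}.
\]
Put $M_j=\sup_{\Sigma_j}|v|$ and $m_*=P\exp(-\eta_n+2^{1-J}|\eta|)$. We have $|v|\le m_*$ at the points of $\mathcal D$ with $y_n\le-1$ and $|y+e_n|\le2^{1-J}$. The half shells are similar to each other. Hence Lemma~\ref{small}(b) gives $\theta=\theta(n)\in(0,1)$ such that, for $J<j<3J$,
\[
M_j\le Cm_*^\theta\max(m_*,M_{j-1},M_j,M_{j+1})^{1-\theta}.
\]
Iterating $J$ times, we get $|v(y)|\le Pe^{\eta\cdot y+\vartheta|\eta|}$ on $\Sigma_{2J}$, with $\vartheta=2^{2-J}+12(1-\theta)^J$. Fix $J$ so that $3\vartheta<\min(r,1/10)$.

Take a cutoff supported in $\mathcal D\cap\{|x+e_n|>2^{-2J-1}\}$ and equal to one on
\[
\{|x|\le\tfrac32,\ x_n\ge-1,\ |x+e_n|\ge2^{-2J}\}.
\]
The last bound for $v$ holds on the support of its gradient. By \eqref{lin} with weight $e^{-\eta\cdot x}$,
\[
|t_y(u)|\le Pe^{\eta\cdot y+\vartheta|\eta|},\qquad y\in\cC(1/2).
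\]

\emph{Step 4. Conclusion.}
Apply Lemma~\ref{glue} to $\hat L_1$ around $y$, with $\varrho=\vartheta$, $\mu_0=1$, $\kappa=c'\lambda$, and radii $13$ and $120$. For every $\hat L_1$-solution $\hat u$ in $B(0,150)$ it gives
\[
|t_y(\hat u)|\le P\sup_{B(y,2\vartheta)}|\hat u|+Pe^{-\kappa}\sup_{B(y,120)}|\hat u| .
\]
Given $u\in\cS_1$, choose such a $\hat u$ with $\|\hat u-u\|_{L^2(X)}\le Ce^{-k}\|u\|$ and with norm at most $Ce^{\K k}\|u\|$. Taking $k=\kappa/2\K$ shows that $B(y,3\vartheta)$ carries $y$.
\end{proof}

\subsection{Shrinking the carriers}
The next lemma is the main step. It replaces a radius that is a negative power of $N$ by one that is exponentially small in $N$. The exponent in the error term is only divided by $e^{CN}$.

\begin{lem}\label{shrink}
There is $N_*$, depending only on $n$, such that the following holds in any frame given by Lemma~\ref{cross}. Let
\[
N_*\le N\le c\log\lambda,\qquad\lambda^{1/2}\le\lambda'\le\lambda,\qquad\tfrac12\le a\le1.
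\]
Suppose that $B(y,N^{-8})$ is a $(P,\lambda')$-carrier for every $y\in\cC(a)$. Take $P$ large enough to serve also for the balls $B(y,C/\lambda)$ in the top layer. Then, for every $y\in\cC(a)$, the ball $B(y,e^{-N(\phi(y)-a)})$ is a $(Pe^{CN^7\log\lambda},\lambda'e^{-CN})$-carrier.
\end{lem}

\begin{proof}
Put
\begin{gather*}
r=N^{-8},\qquad\ell=N^{-3},\qquad\varrho(y)=3re^{-N(\phi(y)-a)},\\
\kappa=2\lambda'e^{-C'N},\qquad\lambda_0=N^7\log\lambda,\qquad\mu_0=N\lambda_0 .
\end{gather*}
Here $C'$ is large, and $c$ is so small that $\kappa\ge\lambda^{1/4}$. Choose representatives $t_y$ on $B(y,r)$. In the top layer choose them on $B(y,C/\lambda)$. Define
\begin{gather*}
H(y)=\sup\{|t_y(u)|:L_1u=0\text{ in }B(y,50r),\ |u(y+z)|\le e^{\Phi_{\varrho(y)}(z)}\},\\
H_*=Pe^{2\lambda_0}+\sup_{\cC(a)}e^{\lambda_0\phi}H<\infty .
\end{gather*}
In the top layer, and where $\phi\le a+1/N$, the weight vanishes on the support of $t_y$. So $H\le CP$ there. For every other point $y_0\in\cC(a)$ we have $B(y_0,2\ell)\subset\cC(a)$, and we shall prove that
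\begin{equation}\label{maxp}
e^{\lambda_0\phi(y_0)}H(y_0)\le\tfrac12H_*+Pe^{C\lambda_0}.
\end{equation}
This gives $H\le Pe^{C\lambda_0}$ on $\cC(a)$. Since $\Phi_\varrho(z)\ge\kappa$ for $|z|\ge2\varrho$, it follows that $B(y,3\varrho(y))$ is a $(Pe^{C\lambda_0},\kappa/2)$-carrier, as required.

\emph{The adapted frame.}
Let $b=\frac N2\nabla\phi(y_0)$ and $z=y-y_0$. Pass to the coordinates
\[
Y=\Xi(y)=\frac{z-b|z|^2}{1-2b\cdot z+|b|^2|z|^2}.
\]
The conformal factor is
\[
|\Xi'|=(1-2b\cdot z+|b|^2|z|^2)^{-1}=1+2b\cdot Y+|b|^2|Y|^2.
\]
Put $q_b(Y)=|b|^2|Y|^2-2(b\cdot Y)^2$. Taylor's formula gives, for $|Y|\le\ell$,
\begin{equation}\label{taylor}
\begin{aligned}
\log\frac{\varrho(y_0)}{\varrho(y)|\Xi'(y)|}&=q_b(Y)+\tfrac N2|Y|^2+O(N^3\ell^3),\\
N(\phi(y)-\phi(y_0))&=2b\cdot Y+2q_b(Y)+\tfrac N2|Y|^2+O(N^3\ell^3).
\end{aligned}
\end{equation}
The implied constants here and in the expansions below depend only on $n$. The first line has no linear term, which is the reason for this choice of frame.

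\emph{Linear weights.}
Let $\mu_0\le|\eta|\le\mu_1$, where $\mu_1=C_n\kappa r/\varrho(y_0)^2$. Let $v$ be an $L_1$-solution in $\{|Y|<\ell\}$ with $|v|\le e^{\eta\cdot Y}$. Choose $\tilde v\in\cS_1$ by \eqref{smallrunge}, with $k=2\mu_1$. If $C'$ is large, then $\mu_1\le\lambda$, and $V=T\tilde v$ differs from $t_y(v)$ by at most $CPe^{-\mu_1}$ for $|Y|\le\ell/3$.

For $|z'|\le50r$ we have $|\Xi(y+z')-\Xi(y)|\le(1+C_nNr)|\Xi'(y)||z'|$. By the definition of $H_*$, it follows that
\[
|V(Y)|\le CH_*\exp\Big(\eta\cdot Y-\lambda_0\phi(y)+\cM\big((1+C_nNr)|\eta|\varrho(y)|\Xi'(y)|\big)\Big).
\]
Put $s_0=\varrho(y_0)|\eta|$ and $\nu_0=s_0\cM'(s_0)$, so that $\nu_0\le C_nr|\eta|$. For $|\xi|\le1$ we have $\cM(s_0e^\xi)=\cM(s_0)+\nu_0\xi+O(\nu_0\xi^2)$. Let
\[
\alpha=\tfrac12(N\nu_0+\lambda_0),\qquad
\psi(Y)=-(\eta-\lambda_0\nabla\phi(y_0))\cdot Y+\Big(\nu_0+\frac{2\lambda_0}N\Big)q_b(Y)+\frac\alpha2|Y|^2 .
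\]
Then \eqref{taylor} gives
\begin{equation}\label{gain}
e^{\psi(Y)}|V(Y)|\le CH_*\exp\Big(\cM(s_0)-\lambda_0\phi(y_0)-\frac\alpha2|Y|^2+C_n\frac{\alpha\ell^2}N\Big).
\end{equation}
Here we used that the error terms, of size $\nu_0(N^3\ell^3+N^4\ell^4+Nr)+\lambda_0N^2\ell^3$, are $O(\alpha\ell^2/N)$.

The weight $\psi$ has the form in Lemma~\ref{carl}, with $\beta\le C_nN\alpha$. The length of its linear part is between $|\eta|/2$ and $2|\eta|$. Moreover
\[
(\alpha+\beta)^2\ell/\alpha\le C_n\alpha/N\le C_n(r+N^{-2})|\eta| .
\]
So that lemma applies with $R=\ell$, once $N\ge N_*(n)$ and $\lambda$ is large. Apply it to $\chi V$, with $\nabla\chi$ supported in $\ell/8\le|Y|\le\ell/4$. Then use \eqref{gain} and an interior estimate at scale $1/\mu_1$. We get
\[
|t_{y_0}(v)|\le C\lambda^{C_n}H_*\exp\big(\cM(s_0)-\lambda_0\phi(y_0)-c_n(N\nu_0+\lambda_0)\ell^2\big).
\]

\emph{Conclusion.}
Let $\varrho'=(1-c_nN\ell^2)\varrho(y_0)$. By convexity, $\cM(s_0)-c_nN\nu_0\ell^2\le\cM(\varrho'|\eta|)$. Hence Lemma~\ref{glue} applies in the coordinates $Y$, with radii $2r$ and $\varrho'$, and with
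\[
Q=C\lambda^{C_n-c_nN}e^{-\lambda_0\phi(y_0)}H_* .
\]
Since $r\ll\ell^2$, we have $\Phi_{\varrho(y_0)}(z)\le\Phi_{\varrho'}(\Xi(y_0+z))$ for $|z|\le50r$. Also $\mu_0\varrho'\le3\log\lambda$. Therefore
\[
H(y_0)\le C\lambda^{C_n}(Q+P).
\]
For $N\ge N_*(n)$ and large $\lambda$ this is \eqref{maxp}.
\end{proof}

\subsection{Proof of Proposition~\ref{local}}
Put $N_J=c\log\lambda$ and $N_{j-1}=N_j^{1/2}$, where $J$ is chosen so that $N_*\le N_0<N_*^2$. Enlarge $N_*$, still depending only on $n$, so that
\[
\sum N_j^{-1/2}\le\tfrac12,\qquad e^{-\sqrt{N_j}}\le N_j^{-16}.
\]
Take the frame given by Lemma~\ref{cross} for $r=N_*^{-16}$. Put $a_0=1/2$ and $a_{j+1}=a_j+N_j^{-1/2}$.

We apply Lemma~\ref{shrink} with $(N,a)=(N_j,a_j)$ for $j=0,\dots,J$ in turn. Each conclusion, restricted to $\cC(a_{j+1})$, supplies the radius $N_{j+1}^{-8}$ needed at the next step. Since $\sum N_j\le2N_J$, the exponents $\lambda'$ stay above $\lambda^{1/2}$ if $c$ is small. Altogether the constant $P$ is multiplied by at most $\exp(C(\log\lambda)^8)$.

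After the last step, $B(y,\lambda^{-c/4})$ is a $(P,\lambda^{1/2})$-carrier for all $y\in\cC(5/4)$. This set is a neighbourhood of $e_n$. Renaming $\lambda$, we see that $x_*$ is good. Hence $W=\Omega_0$, and the proposition follows by compactness.\qed

\section{A bound for the transfer operator}\label{sec:bound}

\subsection{The local norms}
Fix a connected open set $\Omega_1\Subset\Omega_0$ that contains $\overline{\Omega'}$ and meets $3U$. Let $\Lambda=\tau^\gamma$ be given by Proposition~\ref{local} for a neighbourhood of $\overline{\Omega_1}$, with $\gamma<1$. Fix representatives $t_y$ on $B(y,2/\Lambda)$, with error $Ce^{-\Lambda}\|u\|$. Since $Tu$ is H\"older continuous, they can be taken piecewise constant in $y$ on a very fine partition. On matrix functions they act column by column. In this section $N=\log\tau$.

Let $r\ge\Lambda^{-c}$, and let $u$ be an $L_1$-solution in $B(y_0,r)$ with $|u|\le1$. Using \eqref{smallrunge} with $k=\Lambda^{1/2}$, we obtain an $L_2$-solution $v=T\tilde u$ such that
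\begin{equation}\label{assoc}
|v(y)-t_y(u)|\le\exp(-\Lambda^{1/3}),\qquad y\in B(y_0,r/3).
\end{equation}
This error is smaller than every power of $1/\tau$. It will be absorbed in the other errors without comment. Define
\[
\cN(y,r)=1+\sup\{|t_y(u)|:L_1u=0\text{ in }B(y,r),\ |u|\le1\},
\]
which decreases as $r$ increases. There is $C_1\ge1$ such that
\begin{equation}\label{crude}
\cN(y,r)\le\exp\big((\log(1/r))^{C_1}\big),\qquad\Lambda^{-c}\le r\le1/N .
\end{equation}
To see this, use \eqref{smallrunge} with $k=N^C$, so large that $|t_y(u-\tilde u)|\le1$. Then $\|\tilde u\|\le e^\lambda$ with $\lambda=r^{-C}\le\Lambda$, and we apply Proposition~\ref{local} to $\tilde u$ with this $\lambda$. These facts remain true in any fixed frame, with other constants.

\begin{prop}\label{bound}
For every compact $K\subset\Omega_1$ there are $C,\gamma$ such that
\[
\|\cN(\cdot,\tau^{-\gamma})\|_{L^2(K)}\le e^{C\sqrt N}.
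\]
\end{prop}

\subsection{Transport equations for the moments}
Put
\[
r_0=\exp(-N^{1/(2C_1)}),\qquad\delta=N^{-C_1-1},\qquad k_*=\lceil N^2/\delta\rceil.
\]
The letter $\Pi$ stands for any quantity bounded by $N^C$. Let $r(y)$ be a function with $2\Lambda^{-c}\le r(y)\le r_0$ and $|\nabla\log r|\le N$, and set
\[
\nu(y)=\cN(y,(1-2\delta)r(y)).
\]
For a scalar harmonic polynomial $f$, define the matrix $b(y)f=t_y(u)$, where $u$ is the $L_1$-solution in $B(y,r(y))$ with boundary values $f(\cdot-y)I$. Let $\omega=e+ie'$, where $(e,e')$ runs over the orthonormal pairs in $\R^n$, and let $d\omega$ be the invariant probability measure. The \emph{moments} are
\[
b_k(y,\omega)=b(y)\big[(\omega\cdot z)^k\big],\qquad0\le k\le k_* .
\]
For a matrix function $g$ we write
\[
E(g)=\nabla g+iA_2g-igA_1 .
\]

\begin{lem}\label{moments}
Let $Q$ be a ball of radius $1/(Nk_*)$, and let $r$ be the minimum of $r(\cdot)$ on $3Q$. For $y\in Q$, $k<k_*$, and $|h|$ less than half the radius of $Q$,
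\begin{align}
\cN(y,r(y))&\le1+\Pi\sum_{j<k_*}r^{-j}\|b_j(y,\cdot)\|_{L^2(d\omega)}+\Pi r\nu(y),\label{m1}\\
r^{-k}\|b_k(\cdot+h)-b_k\|_{L^2(Q\times d\omega)}&\le\Pi(|h|+r)\|\nu\|_{L^2(3Q)},\label{m2}\\
r^{-k}\|\omega\cdot E(b_k)\|_{H^{-2}(Q)}&\le\Pi r^{1/3}\|\nu\|_{L^2(3Q)}\quad\text{for each }\omega.\label{m3}
\end{align}
\end{lem}

\begin{proof}
In this proof we write $b_k$ for $r^{-k}b_k$, and $\|\nu\|$ for $\|\nu\|_{L^2(3Q)}$. On $3Q$ we have $r\le r(y)\le(1+C/k_*)r$.

Let $\mathcal H$ be the space of harmonic polynomials of degree at most $k_*$, normed by the supremum on $B(0,r)$. Its dimension is at most $\Pi$. By expanding in spherical harmonics, we see that differentiation has norm at most $\Pi/r$ on $\mathcal H$. Likewise, the norm changes by a factor at most $\Pi$ if $r$ is replaced by $(1+O(1/k_*))r$.

Consider a ball of such a radius, and the solution $u$ with boundary values $fI$, where $f\in\mathcal H$ and $\|f\|\le1$. The $W^{1,p}$ estimates show that $|u-fI|\le\Pi r$, and that $\nabla(u-fI)$ has quadratic mean at most $\Pi$. Since $(1-\delta/2)^{k_*}\le r$, it follows that
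\begin{equation}\label{top}
|b_k|\le C\nu,\qquad|b_{k_*}|\le\Pi r\nu .
\end{equation}

\emph{Step 1. Proof of \eqref{m1}.}
Let $\varpi$ be a smooth radial probability density supported in $1-2/k_*<|z|/r<1-1/k_*$. Let $(f_\alpha)$ be an orthonormal basis of $\mathcal H$ in $L^2(\varpi\,dz)$. Put
\[
S_bu(y)=\sum_\alpha\big(b(y)f_\alpha\big)\int\overline{f_\alpha(z)}\,u(y+z)\varpi(z)\,dz .
\]

Let $u$ be a solution in $B(y,r)$ with $|u|\le1$. On $B(y,(1-1/(2k_*))r)$ it is within $\Pi r$ of a harmonic function. The projection of that function on $\mathcal H$ is its Taylor polynomial of degree $k_*$. On $B(y,(1-\delta)r)$ the Taylor remainder is at most $\Pi(1-\delta/2)^{k_*}\le\Pi r$. By the definition of $\nu$, we conclude that
\begin{equation}\label{smooth}
|t_y(u)-S_bu(y)|\le\Pi r\nu(y).
\end{equation}

The spherical harmonics of degree $k$ form an irreducible $O(n)$-module. The $L^2$ norm of $(\omega\cdot z)^k$ on the unit sphere is at least $1/\Pi$. By Schur's lemma,
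\begin{equation}\label{schur}
\|b(y)\|_{\mathcal H^*}\le\Pi\sum_{k\le k_*}\|b_k(y,\cdot)\|_{L^2(d\omega)},
\end{equation}
and the same holds for any functional on $\mathcal H$. Now \eqref{m1} follows from \eqref{top}, \eqref{smooth} and \eqref{schur}.

\emph{Step 2. A first form of the equations.}
Let $\theta\in C_c^\infty(\frac52Q)$, and let $f\in\mathcal H$ with $\|f\|\le1$. Take a standard partition of unity $\chi_j$ subordinate to balls $B_j=B(y_j,r/k_*)$. Expand
\[
\chi_j(y)\theta(y)f(x-y)=\sum_\alpha\vartheta_{j\alpha}(y)f_\alpha(x-y_j),\qquad
|\nabla^l\vartheta_{j\alpha}|\le\Pi\sum_{i\le l}r^{i-l}|\nabla^i\theta| .
\]
Let $u_{j\alpha}$ be the solution in $B(y_j,(1+10/k_*)r)$ with boundary values $f_\alpha(\cdot-y_j)I$. Let $v_{j\alpha}$ be associated with it by \eqref{assoc}. The function
\[
F(y,x)=\sum\vartheta_{j\alpha}(y)u_{j\alpha}(x)
\]
is an $L_1$-solution in $x\in B(y,r)$, and it is within $\Pi r|\theta(y)|$ of $\theta(y)f(x-y)I$. Since $L_2v_{j\alpha}=0$, we have
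\begin{equation}\label{weak}
\sum_{j,\alpha}\int-v\Delta\vartheta+iA_2\cdot(v\nabla\vartheta-\vartheta\nabla v)+(A_2^2+q_2)v\vartheta=0,
\end{equation}
where the indices of $v$ and $\vartheta$ are omitted.

We have $|v_{j\alpha}|\le\Pi\nu$ on $2B_j$. By Caccioppoli's inequality, $\|\nabla v_{j\alpha}\|_{L^2(B_j)}\le\Pi r^{-1}\|\nu\|_{L^2(2B_j)}$. The first term in \eqref{weak} sums to $-\int t_y(\Delta_yF)\,dy$, and
\[
t_y(\Delta_yF)=\Delta\theta\,bf-2\nabla\theta\cdot b\nabla f+O\big(\Pi\nu(r^{-1}|\theta|+|\nabla\theta|+r|\nabla^2\theta|)\big).
\]
Taking $f=(\omega\cdot z/r)^k$, and putting $b_{-1}=0$, we find for $0\le k\le k_*$ that
\begin{equation}\label{rec}
\Delta b_k+\frac{2k}r\,\omega\cdot\nabla b_{k-1}=g_k,\qquad
|\langle g_k,\theta\rangle|\le\Pi\|\nu\|\big(r^{-1}\|\theta\|_{L^2}+r\|\Delta\theta\|_{L^2}\big).
\end{equation}

\emph{Step 3. Proof of \eqref{m2}.}
Multiply all $b_k$ by a cutoff supported in $\frac52Q$ and equal to one on $2Q$. Then \eqref{rec} holds on $\R^n$, with other $g_k$ that obey the same bound. Taking Fourier transforms, we get
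\[
-|\xi|^2\hat b_k+\frac{2ik}r(\omega\cdot\xi)\hat b_{k-1}=(r^{-1}+r|\xi|^2)\hat\gamma_k,\qquad\|\gamma_k\|_{L^2}\le\Pi\|\nu\| .
\]
If $2(k+1)|\omega\cdot\xi|\le r|\xi|^2$, solve this recursion upwards from $0$ to $k$. Otherwise solve it downwards from $k_*$ to $k$. In both cases every multiplier has modulus at most one. Hence
\[
|\hat b_k|\le|\hat b_{k_*}|+\Pi\,\frac{r^{-1}+r|\xi|^2}{|\xi|^2+r^{-1}|\omega\cdot\xi|}\sum_j|\hat\gamma_j| .
\]

For fixed $\xi$, the function $\hat b_k$ is a polynomial of degree $k$ in $\omega$. Such polynomials form a rotation invariant space of dimension at most $\Pi$. So their supremum is at most $\Pi$ times their $L^2(d\omega)$ norm. The set $\{|\omega\cdot\xi|\le t|\xi|\}$ has measure at most $Ct$. For a suitable $t=1/\Pi$, it therefore holds at most half of the $L^2$ mass of $\hat b_k$. With norms in $L^2(d\omega)$, it follows that
\[
\|\hat b_k(\xi)\|\le2\|\hat b_{k_*}(\xi)\|+\Pi(|\xi|^{-1}+r)\sum_j\|\hat\gamma_j(\xi)\| .
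\]
Multiply by $|e^{ih\cdot\xi}-1|\le\min(2,|h||\xi|)$ and use \eqref{top}. This proves \eqref{m2}, even on $\frac32Q$.

\emph{Step 4. Proof of \eqref{m3}.}
Now let $\theta\in C_c^\infty(Q)$ with $\|\theta\|_{H^2}\le1$. Let $b^\sharp$ be the mollification of $b$ at scale $r^{1/3}$, and put $S=S_{b^\sharp}$. By \eqref{m2}, \eqref{top} and \eqref{schur}, the $L^2$ norms near $Q$ satisfy
\[
\|b-b^\sharp\|\le\Pi r^{1/3}\|\nu\|,\qquad\|\nabla^lb^\sharp\|\le\Pi r^{-l/3}\|\nu\| .
\]
We evaluate \eqref{weak} modulo errors $O(\Pi r^{-2/3}\|\nu\|)$.

First we replace $v_{j\alpha}$ by $Su_{j\alpha}$. In the first term the difference is $t_y-S$ applied to the solution $\Delta_yF$. This solution is bounded by $\Pi r^{-1}(|\theta|+|\nabla\theta|+|\nabla^2\theta|)$, so \eqref{smooth} gives an admissible error. For the other terms we apply \eqref{smooth} to $w=v_{j\alpha}-Su_{j\alpha}$, together with
\[
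\|\nabla w\|_{L^2(B_j)}\le\Pi r^{-1}\|w\|_{L^2(2B_j)}+C\|\Delta w\|_{H^{-1}(2B_j)}.
\]
The squares of the last terms sum to at most $\Pi r^{-2/3}\|\nu\|^2$. This follows from the equation for $v_{j\alpha}$ and from the identity
\begin{equation}\label{comm}
-\Delta Su=-S_{\Delta b^\sharp}u-2S_{\nabla b^\sharp}\cdot\nabla u+S\big(i\dv(A_1u)+iA_1\cdot\nabla u-(A_1^2+q_1)u\big),
\end{equation}
which holds for $L_1$-solutions $u$.

Next we integrate by parts in the first term of \eqref{weak} and use \eqref{comm}. Terms in which no derivative falls on $F$ or $A_1F$ are admissible errors. With $S$ acting in $x$, what remains is
\[
\int-2S_{\nabla b^\sharp}\cdot\nabla_xF+iS\big(\dv_x(A_1F)+A_1\cdot\nabla_xF\big)+iA_2\cdot S(\nabla_yF-\nabla_xF)\,dy .
\]
Here we may replace $F$ by $\theta(y)f(x-y)I$, and $\nabla_yF$ by $-\theta\nabla f\,I$. We may also replace $A_1(x)$ by $A_1(y)$. To see this, move the divergence onto the kernel of $S$, write $x=y+z$, and substitute $y\mapsto y-z$. The error is at most $\Pi\|\nabla(\theta b^\sharp)\|_{L^1}$.

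Since $S$ acts as $b^\sharp$ on $\mathcal H$, we arrive at
\[
\int\theta\,\big(\nabla b^\sharp\cdot\nabla f+iA_2\cdot(b^\sharp\nabla f)-i(b^\sharp\nabla f)\cdot A_1\big)\,dy=O(\Pi r^{-2/3}\|\nu\|).
\]
Take $f=(\omega\cdot z/r)^{k+1}$, multiply by $r/(k+1)$, and replace $b^\sharp$ by $b$. This is \eqref{m3}.
\end{proof}

\subsection{Proof of Proposition~\ref{bound}}
In $\Omega_1\cap3U$, Lemma~\ref{transfer} and \eqref{assoc} show that $t_y(u)$ differs negligibly from $u(y)$. So the proposition holds near these points. We argue by connectedness, as in Section~\ref{sec:loc}. It suffices to prove the bound near $e_n$ in a frame in which $\cC=\cC(1/2)$ lies in $\Omega_1$ and the bound is known on the top layer.

For $\theta\in[1/4,1]$ put
\[
r_\theta(y)=\theta r_0\,e^{-\gamma'N(\phi(y)-1/2)},\qquad X(\theta)=\|\cN(\cdot,r_\theta(\cdot))\|_{L^2(\cC)} .
\]
Here $\gamma'$ is so small that Lemma~\ref{moments} applies with $r(\cdot)=r_\theta$, and that $r_\theta$ exceeds the radius for which the bound is known on the top layer.

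Let $\cC'$ be the union of the top layer and $\cC\cap\{\phi\le1/2+1/N\}$. On the second set $r_\theta\ge r_0/C$. So \eqref{crude} and the choice of $r_0$ give
\begin{equation}\label{layers}
\|\cN(\cdot,r_\theta(\cdot))\|_{L^2(\cC')}\le e^{C\sqrt N}.
\end{equation}

Fix $\theta\ge1/2$ and $k<k_*$. Let $\chi$ be equal to one near $\overline{\cC\setminus\cC'}$, supported in $\cC$ at distance at least $c/N$ from its boundary, and such that $|\nabla\chi|\le CN$. Let $e^\psi=r_\theta^{-k}e^{\beta\phi}$, where $\beta$ is a large constant. Then $\psi''\ge\beta I$. The commutator of $\omega\cdot(\nabla-\nabla\psi)$ with its adjoint gives
\[
\|e^\psi w\|_{L^2}\le\frac1{2\sqrt\beta}\|e^\psi\omega\cdot\nabla w\|_{L^2}
\]
for compactly supported $w$.

Apply this to $w=\chi b_k^\flat$, where $\flat$ denotes mollification at scale $r_0^{1/12}$. We have
\[
\omega\cdot\nabla b_k^\flat=(\omega\cdot E(b_k))^\flat-i\big((\omega\cdot A_2)b_k-b_k(\omega\cdot A_1)\big)^\flat .
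\]
The weight is constant up to a bounded factor on each ball $3Q$. By \eqref{m3}, the first term contributes at most $\Pi r_0^{1/6}\|\nu\|_{L^2(\cC)}$. The second is bounded by $C|b_k|^\flat$. By \eqref{m2}, $|b_k|^\flat$ may be replaced by $|b_k^\flat|$ at a cost of $\Pi r_0^{1/12}\|\nu\|_{L^2(\cC)}$, after integration in $\omega$. This term is then absorbed if $\beta$ is large.

The term containing $\nabla\chi$ is supported in $\cC'$, where we use \eqref{top} and \eqref{layers}. Using \eqref{m2} once more, we obtain
\[
\|\chi r_\theta^{-k}b_k\|_{L^2(\cC\times d\omega)}\le e^{C\sqrt N}+\Pi r_0^{1/12}X((1-2\delta)\theta).
\]
For large $N$, the estimates \eqref{m1} and \eqref{layers} now give
\[
X(\theta)\le e^{C\sqrt N}+\tfrac12X((1-2\delta)\theta),\qquad\tfrac12\le\theta\le1 .
\]

Iterate this $\lfloor1/(4\delta)\rfloor$ times, starting from $\theta=1$. By \eqref{crude}, $X\le C\exp(N^{C_1})$. Since $1/\delta=N^{C_1+1}$, the last term is at most one. Thus $X(1)\le e^{C\sqrt N}$. On $\cC(1)$, which is a neighbourhood of $e_n$, we have $r_1\le\tau^{-\gamma'/2}$. This proves the bound there.\qed

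\section{Stability for the magnetic and electric potentials}\label{sec:end}

\subsection{Proof of Theorem~\ref{main}}
Call a quantity \emph{moderate} if it is at most $e^{C\sqrt{\log\tau}}$, and \emph{small} if it is $O(\tau^{-c})$ for some $c>0$. A small quantity remains small after multiplication by a moderate one, or after interpolation with a moderate one.

Choose a connected compact set $K\subset\Omega_1$ that contains $\overline{\Omega'}$ and a ball $B_0\subset3U$. Apply Proposition~\ref{bound} on a neighbourhood of $K$. Then apply Lemma~\ref{moments} with the constant radius $r=2\tau^{-\gamma}$, decreasing $\gamma$ if necessary. The function $\nu$ is moderate in $L^2$. The moment $g_0=b_0$ does not depend on $\omega$, and the vectors $\omega$ span $\C^n$. So by \eqref{m3}, $E(g_0)$ is small in $H^{-2}$ near $K$. Also $g_0-I$ is small on $B_0$.

\emph{Local gauges.}
Cover $K$ by finitely many balls $B_*$ of small fixed radius. On $4B_*$ let $V_1$ be the matrix $L_1$-solution with boundary value $I$, so that $|V_1-I|\le1/2$. Let $V_2$ be associated with it by \eqref{assoc}. On $B(y,r)$, the function $V_1$ is within $Cr^{1/2}$ of the solution with constant boundary value $V_1(y)$. Therefore
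\[
|V_2-g_0V_1|\le Cr^{1/2}\nu .
\]
It follows that $g_*=V_2V_1^{-1}$ is moderate in $W^{1,p}(B_*)$ for each $p<\infty$, and that $g_*-g_0$ is small in $L^2(B_*)$. Hence $E=E(g_*)$ is small in $H^{-2}(B_*)$.

The potentials are bounded in $H^{s/2}$, and multiplication by $C^{1/2}$ functions is bounded on this space. From
\[
\Delta V_j=-i\dv(A_jV_j)-iA_j\cdot\nabla V_j+(A_j^2+q_j)V_j
\]
we see that $V_1$ and $V_2$ are moderate in $H^{1+s/2}(B_*)$. So $E$ and $q_2g_*-g_*q_1$ are moderate in $H^{s/2}(B_*)$. By interpolation, $E$ is small in $L^2(B_*)$, and then in $L^p(B_*)$ for each $p<\infty$.

A direct computation gives
\[
0=L_2(g_*V_1)=-(\nabla+iA_2)\cdot(EV_1)-E\cdot(\nabla+iA_1)V_1+(q_2g_*-g_*q_1)V_1 .
\]
Thus $(q_2g_*-g_*q_1)V_1$ is small in $H^{-1}$. By interpolation again, $q_2g_*-g_*q_1$ is small in $L^2(B_*)$.

\emph{The global gauge.}
On overlaps, the differences of the $g_*$ are small in $L^2$ and moderate in $W^{1,p}$. So they are uniformly small. Combine the $g_*$ by a fixed partition of unity. This gives $g\in W^{1,p}$, with $p>n$, on a connected neighbourhood of $K$, such that
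\begin{equation}\label{final}
\|E(g)\|_{L^p}+\|q_2g-gq_1\|_{L^2}+\sup_{B_0}|g-I|\le C\tau^{-c}.
\end{equation}

We have $|\nabla g|\le C|g|+|E(g)|$. On balls of small fixed radius, Morrey's inequality therefore gives $\sup|g|\le2\inf|g|+C\tau^{-c}$. Following chains of such balls from $B_0$, we get $|g|\le C$ near $K$. Next,
\[
\nabla\det g=i\operatorname{tr}(A_1-A_2)\det g+O(|E(g)|).
\]
The same argument gives $\sup|\det g|\le2\inf|\det g|+C\tau^{-c}$ on each ball. Since $\det g$ is close to one on $B_0$, we obtain $|\det g|\ge1/C$ on $K$ when $\tau$ is large. Finally
\[
A_2-A_1^g=-iE(g)g^{-1},\qquad q_2-q_1^g=(q_2g-gq_1)g^{-1},
\]
and the theorem follows from \eqref{final}.\qed

\subsection{Proof of Theorem~\ref{scalar}}
For $m=1$ we have $q_1^g=q_1$ and $A_1^g=A_1+ig^{-1}dg$. The function $g$ is continuous, belongs to $H^1$ and does not vanish. So $g^{-1}dg$ is locally the differential of a logarithm of $g$, and is closed. Hence $d(A_2-A_1)=d(A_2-A_1^g)$. The $H^{-1}(\Omega')$ norm of this form is at most $C\|A_2-A_1^g\|_{L^2(\Omega')}$, and Theorem~\ref{main} applies.\qed

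\end{document}
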